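\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SLE}{SLE}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\title{Critical percolation in multiply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the scaling limit of the probability that a critical
percolation cluster joins two given boundary components of a finitely
connected plane domain, or two given arcs of one component. Adding a
hole acts on crossing probabilities as an explicit series in the
generators of the Virasoro algebra. This reduces the problem, in any
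connectivity, to Cardy's formulas for the rectangle and the annulus.
\end{abstract}

\section{Introduction}

Color each hexagon of a honeycomb lattice blue or yellow by tossing a
fair coin. As the mesh goes to zero, the probability that two parts of
the boundary of a domain are joined by a blue path tends to a conformal
invariant. What is known about this invariant depends on the topology
of the domain.

\begin{itemize}
\item Simply connected domains\\
In the upper half-plane $\H$, let $x_1<x_2<x_3<x_4$. The arcs
$(x_1,x_2)$ and $(x_3,x_4)$ are joined with probability
\begin{equation}\label{cardy}
\cC(x_1,x_2,x_3,x_4)=\gamma_0\int_0^{\chi}\frac{du}{(u(1-u))^{2/3}},
\qquad \chi=\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)},
\end{equation}
where $\gamma_0=\Gamma(2/3)/\Gamma(1/3)^2$. This was predicted by Cardy
\cite{Ca92} and proved by Smirnov \cite{Smi}.
\item Annuli\\
Cardy's predictions are in \cite{Ca02,Ca06}. Dub\'edat \cite{Dub04}
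characterized crossing probabilities by a parabolic equation, and Sun,
Xu and Zhuang \cite{SXZ} proved that $\{e^{-2\pi\tau}<|z|<1\}$ is
crossed with probability
\begin{equation}\label{annulus}
\sqrt{\tfrac32}\;
\frac{\eta(6i\tau)\,\eta(3i\tau/2)}{\eta(2i\tau)\,\eta(3i\tau)},
\end{equation}
where $\eta$ is Dedekind's function.
\item Higher connectivity\\
Dub\'edat \cite{Dub04} raises the question of the probability that two
given boundary components are joined, and proposes to view it as a
harmonic function on Teichm\"uller space. For three or more components
we know of no formula in the literature. Recent work on conformal
blocks for loop ensembles \cite{JSW,CJSW} concerns correlation functions
of point insertions.
\end{itemize}

In this paper we answer that question in every connectivity, by
computing the effect of one additional hole.

Let $\Sigma$ be a finitely connected plane domain with analytic
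boundary. Marked points cut the boundary into arcs, colored alternately
blue and yellow; a component without marked points counts as one arc.
Fix an event that depends only on which blue arcs are joined by blue
paths, and let $P(\Sigma)$ be its limiting probability. A {\it chart} is
a conformal map $\zeta$ from a part of $\Sigma$ onto the unit half-disk,
sending a piece of one arc to $(-1,1)$. Let $K$ be a closed Jordan
region with analytic boundary in the open half-disk. We write
$P(\Sigma\setminus K)$ for the probability of the same event when all
hexagons of $K$ are given one fixed color. Thus a yellow hole is an
obstacle and a blue hole is a conductor. Every such hole in $\Sigma$
lies in some chart. The formula has three ingredients.

The first is the variation of the domain. Cut $\Sigma$ along a
half-circle of the chart. Glue the outer part back to the half-disk,
after changing its coordinate from $\zeta$ to $\zeta-\eps\zeta^{k+1}$.
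This gives a new domain with a chart. For a function $F$ of a domain with
a chart, let $L_kF$ be the derivative at $\eps=0$. For $k\le-2$ these are
Schiffer's variations. In $\H$ with its own coordinate,
$L_{-k}=-\sum_ix_i^{1-k}\partial_{x_i}$ on functions of the marked
points. Similarly, for a function of $K$, let $\delta_k$ be the
derivative under $K\mapsto(\zeta+\eps\zeta^{k+1})(K)$.

The second is one number attached to the hole. Let $\psi$ map
$\H\setminus K$ conformally onto the cylinder
$\{0<\Im z<m\}/2\pi\Z$, with $\psi(\infty)=0$, and write
$\psi(-1/\xi)=\psi_1\xi+\psi_2\xi^2+\psi_3\xi^3+\cdots$. Put $\sigma=1$
if $K$ has the color of the arc that carries the chart, and $\sigma=0$
otherwise. Define
\begin{gather}
c(K)=\frac{\psi_3}{\psi_1}-\frac{\psi_2^2}{\psi_1^2}
+\psi_1^2A_\sigma(m),\label{cK}\\
A_\sigma(m)=\frac2{15}\,\partial_m\partial_g\Big|_{g=2/3}\log
\sum_{s\in\sigma+2\Z}\sin\big(\pi s(1-g)\big)
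\exp\Big(-\frac{\pi^2(gs-1)^2}{2gm}\Big).\label{Am}
\end{gather}

The third is algebraic. Consider the irreducible representation of the
Virasoro algebra with central charge $0$ and highest weight $2$. Let $T$
be its highest vector, and use the bilinear form with
$\langle T,T\rangle=1$ and $L_k^*=L_{-k}$. For a word
$\mu=(\mu_1,\dots,\mu_r)$ in positive integers, write $|\mu|=\sum\mu_j$,
$L_{-\mu}=L_{-\mu_1}\cdots L_{-\mu_r}$ and
$\delta_\mu=\delta_{\mu_1}\cdots\delta_{\mu_r}$. Choose words such that
the vectors $L_{-\mu}T$ form a basis. Let $(Q^{\lambda\mu})$ be the
inverse of their Gram matrix. It is rational, with one finite block for
each value of $|\mu|$.

\begin{Thm}\label{main}
The function $t\mapsto P(\Sigma\setminus tK)$, $0<t\le1$, extends
holomorphically to a neighborhood of $[0,1]$. Its Taylor series at $0$
is $P(\Sigma)+\sum_{n\ge2}a_nt^n$, where
\begin{equation}\label{an}
a_n=\sum_{|\lambda|=|\mu|=n-2}Q^{\lambda\mu}\;\delta_\lambda c(K)\;
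L_{-\mu}L_{-2}P(\Sigma).
\end{equation}
Consequently, for every $K$,
\begin{equation}\label{sum}
P(\Sigma\setminus K)=P(\Sigma)+\lim_{\eps\downarrow0}\sum_{n\ge2}
\frac{a_n}{\Gamma(1+\eps n)}.
\end{equation}
There is an absolute constant $\rho_0>0$ such that, if
$K\subset\{|\zeta|<\rho_0\}$, the series $\sum a_n$ converges absolutely
and may replace the limit.
\end{Thm}

The idea is the following. Explore the percolation around the hole, and
also outside the chart. What is left is a polygon with a random number
of sides. No interface ends on the hole, so those that come from its
side are joined in pairs. Two such interfaces fuse into a series of
variations of the domain. Hence the hole acts as a vector of the vacuum
representation. Conformal invariance determines this vector from its
first nontrivial coefficient, which we find by solving an equation of
the type introduced in \cite{Dub04}. Convergence comes from a bound on
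the analytic continuation of the crossing probabilities of polygons.

Formula (\ref{an}) has the form of the sewing rule of conformal field
theory \cite{Son}. The action of the Virasoro algebra on $\SLE$
observables goes back to \cite{BB,FW}; we use it, together with the
fusion of two marked points, in the form of \cite{Dub15}. The role of
the vacuum representation in percolation is discussed in \cite{MR}.
Exploring interfaces across an annulus to obtain a polygon is a device
of \cite{GPS}. The braid monodromy of Section \ref{poly} is familiar
from quantum groups \cite{KP}. The sum in (\ref{Am}) is the one in
Cardy's partition function for the $O(n)$ model \cite{Ca06}, and
integrals like those of Section \ref{amp} appear in \cite{Zha15,BKT}.

Section \ref{poly} contains the complex analysis of polygons. In
Section \ref{sew} we prove Theorem \ref{main}, except for the value of
$c(K)$, which is computed in Section \ref{amp}. Section \ref{cross}
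applies the result to domains with any number of holes.

\section{Polygons}\label{poly}

A {\it polygon} is a simply connected domain with an even number $M$ of
marked boundary points and alternating colors. The interfaces that start
at these points pair them. This pairing is the {\it link pattern}. We
use the following known facts.

\begin{itemize}
\item[(P1)] In a finitely connected domain, the interfaces converge in
law, together with their explorations up to a given smooth curve. The
limit is conformally invariant. Its restrictions to disjoint subdomains
are independent, and their laws do not depend on the ambient domain
(\cite{Smi,CN06,CN07,SS}; see Section 2 of \cite{GPS} and of
\cite{SXZ}).
\item[(P2)] The law of the link pattern converges whenever the lattice
polygons converge in the sense of Carath\'eodory. For $\H$ with marked
points $x_1<\dots<x_M$, call the limit $Z(x)$. It is M\"obius invariant
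and satisfies (\cite{CN07,Dub06})
\begin{equation}\label{bpz}
\frac32\,\partial_i^2Z+\sum_{j\ne i}\frac{\partial_jZ}{x_j-x_i}=0,
\qquad 1\le i\le M.
\end{equation}
\item[(P3)] The Russo--Seymour--Welsh (RSW) estimates hold. Three arms
cross a half-annulus with ratio of radii $R$ with probability
$O(R^{-2})$ \cite{Nol}. At least $N$ interfaces cross it with
probability at most $C_R\exp(-cN^2\log R)$, where $c>0$ is absolute
\cite{Aiz}.
\end{itemize}

We view $Z$ as a vector in the space with basis the link patterns,
equipped with the $\ell^1$ norm. The sum of the equations (\ref{bpz}) is
elliptic, so $Z$ is real analytic. To {\it cap} $x_i$ and $x_{i+1}$ is
to join them by an arc outside the domain, erasing a closed loop if one
is formed. Let $e_i$ be the linear map that caps these points and then
adds the link $\{i,i+1\}$. It satisfies $e_i^2=e_i$ and $\|e_i\|=1$.

\begin{Lem}\label{mono}
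The function $Z$ continues analytically along any path of configurations
of distinct complex points, and grows at most polynomially at
collisions. Near a real configuration where only $x_i$ and $x_{i+1}$
collide, the functions
$$e_iZ\qquad\text{and}\qquad(x_{i+1}-x_i)^{-1/3}(1-e_i)Z$$
are holomorphic and symmetric in these two points. In particular, a
half-turn exchanging them multiplies $Z$ by
$e^{\pm i\pi/3}+e^{\mp i\pi/3}e_i$.
\end{Lem}

\begin{proof}
Let $d$ be the least distance between two of the points. By
differentiating (\ref{bpz}), every scaled derivative
$d^{|I|}\partial^IZ$ is a combination, with bounded coefficients, of
those in which no variable is repeated. These finitely many derivatives
therefore solve a linear system of first order, whose coefficients are
rational with poles only at collisions. This gives the continuation and
the growth bound. It also shows that the space of solutions has finite
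dimension.

Put $\eps=x_{i+1}-x_i$ and use the midpoint as another variable.
Decompose the space of solutions under the half-turn. By the growth
bound, every solution is a finite sum of terms $\eps^a(\log\eps)^bh$,
with $h$ holomorphic and even in $\eps$. By (\ref{bpz}), a leading
exponent is a root of $a(3a-1)$. The roots are simple and do not differ
by an integer. So every solution has the form $h_0+\eps^{1/3}h_1$, and
each $h_j$ vanishes identically if it vanishes at $\eps=0$.

As $\eps\downarrow0$, the two points are linked with probability tending
to $1$. Hence $(1-e_i)Z\to0$, and this function has no term $h_0$.
Changing the color of the short arc affects the capped pattern only if
three arms go from this arc to a macroscopic distance. Hence $e_iZ$ is
within $O(\eps^2)$ of its limit, and has no term $h_1$. Finally
$e_i+e^{\pm i\pi/3}(1-e_i)=e^{\pm i\pi/3}+e^{\mp i\pi/3}e_i$.
\end{proof}

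These matrices are the crossings of Kauffman's bracket \cite{Kau} at the
value $A=e^{i\pi/3}$. A loop then has weight $-A^2-A^{-2}=1$, and a curl
has weight $-A^3=1$. The bracket of a tangle is thus invariant under
isotopy. We record one consequence:
\begin{quote}
$(*)$\quad If a group of consecutive points is capped in pairs, then a
full twist of this group does not change the capped vector.
\end{quote}

\begin{Lem}\label{bound}
Continue $Z$ along a piecewise analytic path that starts at a real
configuration. Let $V$ be the sum, over all pairs $j<k$, of the total
variation of $\arg(x_j-x_k)$. Then $\|Z\|\le2^{V/\pi}$ at the end of the
path.
\end{Lem}

\begin{proof}
Let $x$ be the endpoint, and put $x^s=\Re x+s\,\Im x$ for $s\in\H$. The
points of $x^s$ are distinct, and $x^i=x$. So $s\mapsto Z(x^s)$ is
holomorphic in $\H$. It has polynomial growth at finitely many boundary
points, and is continuous at the others.

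For real $s$, the configuration $x^s$ is real. There $Z(x^s)$ is a braid
matrix applied to a probability vector. To find the braid, apply the map
$z\mapsto\Re z+s'\Im z$ to the whole path and let $s'$ go from $i$ to
$s$. This gives a diagram with one crossing each time
$\Re(x_j-x_k)+s\,\Im(x_j-x_k)$ vanishes along the path. Call $n(s)$ the
number of crossings. Each has norm at most $2$, so
$\|Z(x^s)\|\le2^{n(s)}$ for almost every real $s$. Since $\log\|Z\|$ is
subharmonic,
$$\log\|Z(x)\|\le\frac{\log2}\pi\int_\R\frac{n(s)\,ds}{1+s^2}
=\frac{\log 2}\pi\,V.\qedhere$$
\end{proof}

The double of a polygon is a sphere with marked points. Regluing it with
a complex parameter produces a complex configuration, to which we shall
apply Lemma \ref{bound}.

\begin{Lem}\label{glue}
Let a sphere with marked points contain an embedded annulus
$\{r_1<|\zeta|<r_2\}$ with no marked point. Reglue it along a circle of
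this annulus by a holomorphic family of maps $\phi_u$, with $\phi_0$ the
identity. Fix a point $\zeta_0$ of the annulus outside that circle, and
uniformize by the coordinate equal to $1/(\zeta-\zeta_0)+o(1)$ at
$\zeta_0$. Then the marked points move holomorphically, and
$|\partial_u\log(x_j-x_k)|\le C$ for $|u|\le1/C$. The constant depends
neither on the embedding nor on the marked points.
\end{Lem}

\begin{proof}
The regluing is realized by a quasiconformal map of the sphere that is
conformal outside a thin annulus around the circle. It depends
holomorphically on $u$, by the Ahlfors--Bers theorem. With our
normalization these maps form a compact family as the embedding varies.
By Koebe's theorem they are uniformly bi-Lipschitz outside
$\{r_1<|\zeta|<r_2\}$. Hence $\log|x_j-x_k|$ changes by a bounded amount
when $u$ ranges over a fixed disk. The Borel--Carath\'eodory inequality
bounds the derivative.
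\end{proof}

\section{Sewing a hole}\label{sew}

We first prove the analyticity in Theorem \ref{main}. Choose radii
$\rho_1<\rho_2<\rho_3<\rho_4<1$ with $K\subset\{|\zeta|<\rho_1\}$, and
make two explorations.

In $\Sigma$, reveal everything outside the half-disk of radius $\rho_4$.
Follow each interface that enters it, until it leaves again or reaches
radius $\rho_3$. Let $N$ be the number that reach $\rho_3$. The
unexplored component that contains the half-disk of radius $\rho_3$ is a
polygon $\cO$, whose marked points are the $N$ tips. It inherits the
chart. Given what has been revealed, and the colors in the other
components, the event depends only on the link pattern of $\cO$. Its
conditional probability $F(\cO)$ is a linear form in $Z$, of norm at
most $1$.

In $\H\setminus K$, reveal everything inside radius $\rho_1$. Follow the
interfaces outward in the same way, up to radius $\rho_2$. This gives a
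hull with $N'$ tips. The interfaces pair these tips through the explored
region, and the pairing $\beta$ is planar. It makes no difference to the
event on which side of $K$ they pass. We call the hull, the tips and
$\beta$ an {\it inner datum} $I$.

Now remove from $\cO$ the hull scaled by $t$. This leaves a polygon with
$M=N+N'$ marked points. Cap the inner ones by $\beta$, apply $F$, and
call the result $F_I(\cO;t)$. By (P1) and (P2),
\begin{equation}\label{super}
P(\Sigma)=\E\,F(\cO),\qquad P(\Sigma\setminus tK)=\E\,F_I(\cO;t)
\quad(0<t<\rho_3/\rho_2).
\end{equation}
Here $I$ is independent of $(\cO,F)$, and its law does not depend on
$t$.

The double of the last polygon is obtained by sewing two spheres, and
this can be done with a complex $t$. Fix $t_1$ with
$1<t_1<\rho_3/\rho_2$, and apply Lemma \ref{glue} to the parameter
$\log t$. Then Lemma \ref{bound} gives
\begin{equation}\label{gauss}
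|F_I(\cO;t)|\le\exp\big(C\,|\arg t|\,M^2\big),\qquad 0<|t|<t_1.
\end{equation}
By (P3), the second expectation in (\ref{super}) is holomorphic in a
sector $\{|\arg t|<\theta_0,\ |t|<t_1\}$.

To treat $t=0$, make the explorations between the radii $1$ and $R$ on
the inner side, and between $1/2$ and $1/R$ on the outer side. For
$|t|<t_0=1/(10R^2)$ the two sides are separated by an annulus of
definite modulus. So (\ref{gauss}) holds with an absolute constant $C$.
By $(*)$, $F_I(\cO;t)$ is single valued in $t$. It is bounded by
$\exp(C\pi M^2)$, hence holomorphic at $0$. For a large absolute $R$
this bound is integrable, by (P3). Thus $P(\Sigma\setminus tK)$ is
holomorphic in $\{|t|<t_0\}$, and bounded there uniformly in $K$.

This proves the first and the last assertions of Theorem \ref{main},
with $\rho_0=t_0/2$. Formula (\ref{sum}) follows from Mittag-Leffler's
summation theorem: if $\sum a_nt^n$ continues analytically along
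$[0,1]$, then its value at $1$ is the limit of
$\sum a_n/\Gamma(1+\eps n)$ \cite[Theorem 32]{Har}.

The same estimates apply to any finite sequence of Schiffer variations
inside the chart. These do not affect the outer exploration, and for
small complex parameters $u$ we get the bound $\exp(C|u|N^2)$. So
$P(\Sigma)$ is analytic under such variations, and
\begin{equation}\label{Lsuper}
L_{-\mu}P(\Sigma)=\E\,L_{-\mu}F(\cO).
\end{equation}

\medskip

We turn to the Taylor coefficients. The operators $L_k$ satisfy
$[L_j,L_k]=(j-k)L_{j+k}$. A probability $F$ does not depend on the
chart, so $L_kF=0$ for $k\ge-1$. Let $\cV=\bigoplus_n\cV_n$ be the
vacuum representation of central charge $0$. It is generated by a vector
$\mathbf 1$, subject to $L_k\mathbf 1=0$ for $k\ge-1$. Then
$v\mapsto vF$ is a morphism from $\cV$ to functions of a polygon with a
chart.

We have $\cV_1=0$. Moreover $\bigoplus_{n\ge2}\cV_n$ is the irreducible
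representation of highest weight $2$, generated by $T=L_{-2}\mathbf 1$,
and it is the only proper nonzero submodule \cite{FF}. Since
$L_{-2}\cC\ne0$, it follows that
\begin{equation}\label{faith}
v\mapsto v\,\cC\quad\text{is injective on }\cV.
\end{equation}

\begin{Lem}\label{fusion}
For each inner datum $I$ there are vectors $w_n\in\cV_n$, independent of
$\cO$ and $F$, such that the Taylor series of $F_I(\cO;t)$ is
$\sum_nt^n\,(w_nF)(\cO)$.
\end{Lem}

\begin{proof}
Suppose first that the hull is empty. The inner datum consists of real
points $y_1<y_2<\cdots$ and of $\beta$. Write $F_\beta(ty)$ for
$F_I(\cO;t)$. We argue by induction on the number of caps.

Equation (\ref{bpz}) says that $\frac32\partial^2$ at a marked point $y$
cancels the effect of moving everything else by the vector field
$1/(\zeta-y)$. This statement is the same in every chart. Indeed, if
$W=au+bu^2+\cdots$, then $u^{-1}\partial_u=(a^2/W+3b+O(W))\partial_W$,
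and the term $3b$ cancels the first order term of
$\frac32\partial_u^2$.

Some cap of $\beta$ joins neighbors $y_j$ and $y_{j+1}=y_j+\eps$. Remove
it to get $\beta'$. By Lemma \ref{mono}, $F_\beta=\sum_l\eps^lF_l$ for
small $\eps$, and $F_0=F_{\beta'}$. Let $\Lambda_{-k}$ be the operator
$L_{-k}$ based at $y_j$, which moves the outer part and the other inner
points. Use translation invariance to eliminate $\partial_{y_j}$ from
the equation at $y_{j+1}$, and expand in $\eps$. This gives
$$\frac{l(3l-1)}2\,F_l=\sum_{k=1}^l\Lambda_{-k}F_{l-k}.$$
So $F_l$ is a universal polynomial of degree $l$ in the $\Lambda_{-k}$,
applied to $F_{\beta'}$, where $\Lambda_{-k}$ has degree $k$. Expanding
$(\zeta-y_j)^{1-k}$ in powers of $1/\zeta$, we have
$$\Lambda_{-k}=\sum_{r\ge0}\binom{k+r-2}{r}y_j^r\,L_{-k-r}
-\sum_{i\ne j,j+1}(y_i-y_j)^{1-k}\partial_{y_i}.$$
Replace $y$ by $ty$. By the induction hypothesis, the coefficient of
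$t^n$ in each term $(t\eps)^lF_l$ has the form $wF$, with $w\in\cV_n$
independent of $\cO$ and $F$. The families $(wF(\cO))_{\cO,F}$ with
$w\in\cV_n$ form a space of finite dimension. So the coefficient of
$t^n$ in $F_\beta(ty)$ belongs to this space when $\eps$ is small
compared with the other gaps. This coefficient is analytic in $y$, and
therefore belongs to it for all $y$.

For a general datum, let $\phi(\zeta)=\zeta+\sum_{k\ge2}\phi_k\zeta^{1-k}$
map the complement of the hull onto $\H$, and let $y$ be the images of
the tips. Then $F_I(\cO;t)$ is $F_\beta(ty)$, evaluated on $\cO$ reglued
by $t\phi(\zeta/t)$. The expansion of this regluing in powers of $t$
consists of polynomials in the operators $t^kL_{-k}$. It preserves the
stated form.
\end{proof}

By (\ref{faith}), the norm of $w_n$ is controlled by the values of
$w_n\cC$ on finitely many polygons with charts. By (\ref{gauss}) and
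Cauchy's formula, these values are integrable if $R$ is large. Put
$v_n(K)=\E\,w_n$. Then (\ref{super}), (\ref{Lsuper}) and independence
give, for small $t$,
\begin{equation}\label{state}
P(\Sigma\setminus tK)=\sum_{n\ge0}t^n\,v_n(K)\,P(\Sigma).
\end{equation}
The vectors $v_n(K)\in\cV_n$ do not depend on $\Sigma$ or on the event.
They depend on the colors only through $\sigma$. We have
$v_0=\mathbf 1$ and $v_1=0$. For the rest of this section, {\it define}
$c(K)$ by $v_2(K)=c(K)T$.

\begin{Lem}\label{ward}
For $k\ge1$ and $n\ge0$, we have $\delta_kv_n(K)=L_kv_{n+k}(K)$.
\end{Lem}

\begin{proof}
Let $\Phi_\eps$ be the flow of $\zeta^{k+1}\partial_\zeta$. Moving the
hole $tK$ by $\Phi_\eps$ is the same as changing the chart by
$\Phi_{-\eps}$, which acts on $\cV$ as $\exp(\eps L_k)$. Also
$\Phi_\eps(tK)=t\,\Phi_{\eps t^k}(K)$. Apply (\ref{state}) to $\cC$ in
both ways. Its remainders are uniform in the hole, so (\ref{faith})
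allows us to compare the components in $\cV_n$. For $\eps=\pm1$ and
$t\to0$, we find
$$v_n\big(\Phi_{\eps t^k}(K)\big)=v_n(K)+\eps t^kL_kv_{n+k}(K)+o(t^k).
\qedhere$$
\end{proof}

Let $|\lambda|=n-2$. Applying the lemma repeatedly gives
$$\langle L_{-\lambda}T,v_n(K)\rangle
=\langle T,L_{\lambda_r}\cdots L_{\lambda_1}v_n(K)\rangle
=\delta_\lambda c(K).$$
The form is nondegenerate, so
$v_n(K)=\sum Q^{\lambda\mu}\,\delta_\lambda c(K)\,L_{-\mu}T$. This is
(\ref{an}). It remains to prove that $c(K)$ is given by (\ref{cK}) and
(\ref{Am}).

\section{The amplitude of a hole}\label{amp}

Consider the cylinder $\{0<\Im z<m\}/2\pi\Z$ with marked points
$x_1<x_2<x_3<x_4<x_1+2\pi$ on its lower boundary. Let $(x_1,x_2)$ and
$(x_3,x_4)$ be blue, and let $P$ be the probability that they are
joined. The upper boundary is the hole. It is yellow if $\sigma=1$ and
blue if $\sigma=0$.

Write $\Delta_r=\prod_{i<j\le r}|x_j-x_i|^{1/3}$, and let $\cC_\infty$
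be (\ref{cardy}) with $x_4=\infty$. For any function $v$,
differentiating (\ref{cardy}) gives
\begin{equation}\label{dd}
\sum_{i\le4}v(x_i)\partial_i\cC=\gamma_0\Delta_4\,v[x_1,\dots,x_4],
\qquad
\sum_{i\le3}v(x_i)\partial_i\cC_\infty=-\gamma_0\Delta_3\,v[x_1,x_2,x_3],
\end{equation}
where the brackets are divided differences.

\begin{Lem}\label{cluster}
Take a half-disk of radius $r\le\min(m,1)$ centered at a point $p$ of
the lower boundary. Suppose that it contains either all four marked
points, or exactly the first three, and that these lie within $r/10$ of
$p$. Then, respectively,
$$P=\cC+\gamma_0\Delta_4S\qquad\text{or}\qquad
P=\cC_\infty+\gamma_0\Delta_3S.$$
Here $S$ is holomorphic in the points of the half-disk, and
$|S|\le Cr^{-2}$ or $|S|\le Cr^{-1}$ respectively.
\end{Lem}

\begin{proof}
Make the outer exploration of Section \ref{sew} in the half-disk. Given
its outcome, the law of the pattern of the four points is obtained from
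$Z$ by joining the outer tips. This operation commutes with the $e_i$ of
the inner points. On patterns of four points, $e_i$ sends all
probability vectors to the same vector. So the difference between this
law and the one given by $\cC$, or by $\cC_\infty$, is killed by these
$e_i$.

By Lemma \ref{mono}, its quotient by $\Delta_4$, or by $\Delta_3$, is
single valued and holomorphic outside a set of codimension $2$. It is
therefore holomorphic. Bound it on a torus $|x_i-p|=r_i$ with distinct
radii comparable to $r$. Only four points or fewer move, so $V=O(N+1)$
in Lemma \ref{bound}. The conditional version of $S$ is thus at most
$C^{N+1}r^{-2}$, or $C^{N+1}r^{-1}$. Take expectations, using (P3).
\end{proof}

Let $x_1,x_2,x_3$ tend to $p$, and put $\nu=x_4-p\in(0,2\pi)$. Define
$G$ by
$$P=\cC_\infty-\gamma_0\Delta_3\,\big(G(\nu,m)+o(1)\big).$$
If $P$ is replaced by $\cC$, the corresponding function is $1/\nu$. Let
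$A(m)$ be the value $S(p,p,p,p)$ in the first case of the lemma. That
case applies when $\nu$ is small, and also, with $x_4-2\pi$ in place of
$x_4$, when $\nu$ is close to $2\pi$. We obtain
\begin{equation}\label{ends}
G=\frac1\nu-A(m)\nu+O(\nu^2)\quad(\nu\to0),\qquad
G=\frac1{\nu-2\pi}+O(2\pi-\nu)\quad(\nu\to2\pi).
\end{equation}
Using both cases of the lemma, there is a constant $C$ such that, for
small $m$,
\begin{equation}\label{polyb}
\Big|G-\frac1\nu-\frac1{\nu-2\pi}\Big|\le m^{-C}.
\end{equation}

The number $A(m)$ determines $c(K)$. Take $\H$ with marked points
$-1/\xi_i$, where $\xi_1<\dots<\xi_4$. In the variables $\xi_i$ we have
$L_{-2}=\sum\xi_i^3\partial_{\xi_i}$, so
$L_{-2}\cC=\gamma_0\Delta_4(\xi)$ by (\ref{dd}). Map $\H\setminus tK$ to
the cylinder, and use Lemma \ref{cluster} and (\ref{dd}). The crossing
probability is
$$\cC+t^2\gamma_0\Delta_4(\xi)\Big(\frac{\psi_3}{\psi_1}
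-\frac{\psi_2^2}{\psi_1^2}+\psi_1^2A(m)\Big)+o(t^2).$$
So (\ref{cK}) holds with $A$ in place of $A_\sigma$. We must show that
$A=A_\sigma$.

\medskip

Let $\vartheta(\nu)$ be the multiple of Jacobi's function
$\theta_1(\nu/2)$, with nome $e^{-m}$, such that $\vartheta'(0)=1$. Its
zeros form the lattice $2\pi\Z+2im\Z$. Put
$H=2\vartheta'/\vartheta$. With $q=e^{-2\pi^2/m}$, the modular
transformation gives
\begin{equation}\label{mod}
\vartheta(\nu)=\frac m\pi\,e^{\nu(2\pi-\nu)/4m}\,\Pi(\nu),\qquad
\Pi(\nu)=\prod_{n\ge0}
\frac{(1-q^ne^{-\pi\nu/m})(1-q^ne^{-\pi(2\pi-\nu)/m})}{(1-q^{n+1})^2}.
\end{equation}
On $(0,2\pi)$ the function $\log\Pi$ is concave and symmetric about
$\pi$. Hence
\begin{equation}\label{Hb}
H'\le-1/m,\qquad(\nu-\pi)H\le-(\nu-\pi)^2/m.
\end{equation}

Explore the interface from $x_4$. In the cylinder it is an $\SLE_6$, and
each $x_j-x_4$ evolves with drift $H(x_j-x_4)$ and common noise
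$\sqrt6\,dB$, while $m$ decreases at unit speed \cite{Dub04,Zha04}. The
conditional crossing probability is a martingale, so
$$\partial_mP=3\,\partial_4^2P+\sum_{j\le3}H(x_j-x_4)\,\partial_jP$$
in the sense of distributions. Insert $P=\cC_\infty+\gamma_0\Delta_3S$,
use (\ref{dd}), and restrict to $x_1=x_2=x_3$. We get
\begin{equation}\label{pde}
\partial_mG=3G''+(HG)'-\tfrac12H''.
\end{equation}
By parabolic regularity, $G$ is smooth.

We also need the behavior as $m\to0$:
\begin{equation}\label{term}
G=(2\sigma-1)\frac{\pi}{2m}+O(e^{-c/m}),\qquad|\nu-\pi|\le1.
\end{equation}
The cylinder is then a thin strip, and $x_4$ is far from $p$ on both
sides. By RSW, except with probability $e^{-c/m}$, the strip has
transversal crossings of both colors on each side, between $p$ and
$x_4$. On that event the outer tips near $p$ are joined as in an
infinite strip. In this strip the fourth marked point is at the end
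where the two boundaries have different colors. That is the right end if
$\sigma=1$, and the left end if $\sigma=0$. The conditional version of
$G$ is at most $C^{N+1}/m$. So, by the Cauchy--Schwarz inequality, $G$
differs from its value in the infinite strip by $O(e^{-c/m})$. The maps
$\pm\exp(\pm\pi z/m)$ and (\ref{dd}) show that this value is
$\pm\pi/2m$.

\begin{Lem}\label{unique}
At most one function $G$ satisfies (\ref{polyb}), (\ref{pde}) and
(\ref{term}), and differs from $1/\nu$ and $1/(\nu-2\pi)$ by $o(1)$ at
the two ends, locally uniformly in $m$.
\end{Lem}

\begin{proof}
Let $u$ be $m$ times the difference of two such functions. It vanishes
at both ends, and $\partial_mu=3u''+Hu'+(H'+1/m)u$. Start from
$(\nu_0,m_0)$ and run $d\nu=\sqrt6\,dB+H\,dt$, with $m=m_0-t$, killed at
$0$ and $2\pi$. By the first bound in (\ref{Hb}),
$|u(\nu_0,m_0)|\le\E|u(\nu_m,m)|$ for $0<m<m_0$.

Let $y_k$ be the expectation of $(\nu-\pi)^{2k}$ on survival. By It\^o's
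formula and the second bound in (\ref{Hb}),
$dy_k/dt\le6k(2k-1)y_{k-1}-2ky_k/m$. By induction, $y_k\le C_km^k$. So
$|\nu_m-\pi|>1$ with probability $O(m^k)$ for every $k$. By
(\ref{polyb}) and (\ref{term}), $\E|u(\nu_m,m)|\to0$ as $m\to0$.
\end{proof}

We now exhibit a solution. It is the derivative of a family of integrals
with respect to an auxiliary parameter $g$, which stands for $4/\kappa$.
For $g$ close to $2/3$, put
\begin{align*}
\Theta_g(m,y)&=m^{-1/2}\sum_{s\in\sigma+2\Z}\sin\big(\pi s(1-g)\big)
\exp\Big(-\frac{g\,(y+2\pi s-2\pi/g)^2}{8m}\Big),\\
Y_g(\nu,m)&=n_g(m)\,\vartheta(\nu)^{g/2}\int_0^\nu
\big(\vartheta(w)\vartheta(\nu-w)\big)^{-g}\,\Theta_g(m,2w-\nu)\,dw,\\
\tilde G&=-\tfrac23\,\partial_\nu\partial_gY_g\big|_{g=2/3}.
\end{align*}
The factor $n_g(m)$ is chosen so that $Y_g\sim\nu^{1-3g/2}$ as
$\nu\to0$. This is possible because of Euler's pentagonal number
theorem. For both values of $\sigma$, it shows that $\Theta_{2/3}(m,0)$
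is a nonzero constant times $m^{-1/2}\eta(i\pi/m)$, hence times
$\eta(im/\pi)$. We check that $\tilde G$ satisfies the hypotheses of
Lemma \ref{unique}.

\smallskip
{\it The equation.} Put $h_s=((gs-1)^2-(g-1)^2)/4g$. Thus $h_1=0$ and
$h_2=(3g-2)/4$. Consider
$$\Phi=\vartheta(x'-x)^{g/2}\,\vartheta(w-x)^{-g}\,\vartheta(x'-w)^{-g}\,
\Theta_g(m,2w-x-x').$$
Let $a,b,c$ be the values of $\vartheta'/\vartheta$ at $x'-x$, $w-x$,
$x'-w$, and let $a',b',c'$ be the values of its derivative. We have
$\partial_m\Theta_g=\frac2g\partial_y^2\Theta_g$. Also
$\partial_m\vartheta-\vartheta''$ is $\vartheta$ times a function of
$m$. Direct substitution then shows that
$$\frac1\Phi\Big[\partial_m\Phi-\tfrac2g\partial_x^2\Phi
-H(x'-x)\partial_{x'}\Phi-h_2H'(x'-x)\Phi
-\partial_w\big(H(w-x)\Phi\big)\Big]$$
equals $-g\,[(a-b-c)^2+a'+b'+c']$ plus a function of $m$ and $g$. This
last bracket depends only on $m$, by the Frobenius--Stickelberger
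identity. The integral over $(x,x')$ is a multiple of the integral over
a Pochhammer contour, on which the total derivative contributes nothing.
Therefore
\begin{equation}\label{Ypde}
\partial_mY_g=\tfrac2gY_g''+HY_g'+h_2H'Y_g+b_g(m)Y_g
\end{equation}
for some function $b_g(m)$.

\smallskip
{\it The end $\nu=0$.} Substitute $w=\nu u$. Then $\nu^{3g/2-1}Y_g$ is
seen to be analytic and even. We have
$\log\vartheta=\log\nu+\frac12\nu^2\partial_m\log\eta(im/\pi)+O(\nu^4)$.
Under the weight $(u(1-u))^{-g}$, the mean of $(1-2u)^2$ is $1/(3-2g)$.
This gives
\begin{equation}\label{Yexp}
Y_g=\nu^{1-3g/2}\Big(1+\frac{g\,\nu^2}{4(3-2g)}\,\partial_m\log
\frac{\Theta_g(m,0)}{\eta(im/\pi)}+O(\nu^4)\Big).
\end{equation}
In particular $Y_{2/3}=1+O(\nu^4)$. Letting $\nu\to0$ in (\ref{Ypde}),
we get $b_{2/3}=0$. If $Y_{2/3}-1$ had a first nonzero term of degree
$n$, then (\ref{Ypde}) would force $n(3n-1)=0$. So $Y_{2/3}\equiv1$.

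Differentiating (\ref{Ypde}) in $g$ and in $\nu$ now shows that
$\tilde G$ solves (\ref{pde}). Differentiating (\ref{Yexp}) gives
\begin{equation}\label{Gexp}
\tilde G=\frac1\nu-A_\sigma(m)\,\nu+O(\nu^3).
\end{equation}

\smallskip
{\it The end $\nu=2\pi$.} For real $w$, let
$$f(w)=|\vartheta(w)\vartheta(\nu-w)|^{-g}
\exp\Big(-\frac{g\,(2w-\nu+2\pi\sigma-2\pi/g)^2}{8m}\Big).$$
The singular points of $f$ cut $\R$ into consecutive intervals $J_j$,
$j\in\Z$, with $J_0=(0,\nu)$. Let $W_j$ be the integral of $f$ over
$J_j$. Continue $f$ from $J_0$ to functions $f_\pm$ on the strips
$0<\pm\Im w<2m$. Their boundary values on $J_j$ are $e^{\pm i\pi gj}f$.

By the quasi-periodicity of $\vartheta$, the ratio $f_+(w+2im)/f_-(w)$
is constant. Evaluating it at $w=\nu/2-im$ gives $e^{-2i\pi g\sigma}$.
Shifting the contour of integration, we obtain
$$\sum_j\sin\big(\pi g(\sigma+j)\big)\,W_j=0.$$
Recall that $\sin(\pi s(1-g))=(-1)^{s+1}\sin(\pi gs)$. So the sum of
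$\sin(\pi(\sigma+j)(1-g))W_j$ over even $j$ equals the sum over odd $j$.
After a translation of each interval, these two sums are, up to the
factor $m^{1/2}$, the integrals that define $Y_g$ at $(\sigma,\nu)$ and
at $(1-\sigma,2\pi-\nu)$. Hence
$\tilde G_\sigma(\nu)=-\tilde G_{1-\sigma}(2\pi-\nu)$. The condition at
$2\pi$ follows from (\ref{Gexp}).

\smallskip
{\it Small $m$.} Insert (\ref{mod}) in $Y_g$. Up to a factor independent
of $s$ and $\nu$, the term of index $s$ is $\sin(\pi s(1-g))$ times
$$\Pi(\nu)^{g/2}\int_0^\nu\big(\Pi(w)\Pi(\nu-w)\big)^{-g}
\exp\Big(-\frac\pi m\big[wh_{s+1}+(\nu-w)h_{s-1}+(2\pi-\nu)h_s\big]\Big)dw.$$
At $g=2/3$ we have $h_s=(s-1)(s-2)/6$. This vanishes for $s=1,2$, and is
at least $1/3$ otherwise.

Take complex $g$ with $|g-2/3|\le m$, and complex $\nu$ within distance
$m/2$ of $[0,\pi]$. The real parts of all the exponents are then bounded
above by a constant, and the normalization is dominated by the term
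$s=1$ or $s=2$. So $\nu^{3g/2-1}Y_g$ is bounded by a power of $1/m$.
Cauchy's formula gives (\ref{polyb}) on $(0,\pi]$, and the symmetry
gives it on $[\pi,2\pi)$.

Finally let $\nu$ be within $m/2$ of $[\pi-1,\pi+1]$, and let $g$ be in
a fixed small disk around $2/3$. Up to a relative error $O(e^{-c/m})$,
only one term contributes. It is $s=1$ if $\sigma=1$, and its integral
is concentrated near $w=\nu$. It is $s=2$ if $\sigma=0$, and its
integral is concentrated near $w=0$. In both cases
$$Y_g=C(m,g)\exp\big(-(2\sigma-1)\pi\nu h_2/m\big)
\big(1+O(e^{-c/m})\big).$$
Since $Y_{2/3}\equiv1$, we may differentiate $\log Y_g$ instead of
$Y_g$. As $\partial_gh_2=3/4$, Cauchy's formula gives (\ref{term}).

\smallskip
By Lemma \ref{unique}, $G=\tilde G$. Comparing (\ref{ends}) with
(\ref{Gexp}) gives $A=A_\sigma$. The proof of Theorem \ref{main} is
complete.

\section{Crossing of a multiply connected domain}\label{cross}

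Let $D$ be a domain with $n$ boundary components, none reduced to a
point. By conformal invariance we may assume that they are analytic
curves.

\begin{Cor}
The limiting probability that two given boundary components of $D$ are
joined by a blue path in $D$ is obtained from (\ref{annulus}) by $n-2$
applications of formulas (\ref{an}) and (\ref{sum}). The limiting
probability that two given arcs of one component are joined is obtained
from (\ref{cardy}) by $n-1$ applications. The same holds if any of the
remaining components are wired, that is, colored blue.
\end{Cor}

\begin{proof}
Fill in the components that are not named in the event. This leaves an
annulus or a conformal rectangle. Put them back one at a time, as yellow
holes, or as blue holes if they are wired. Each hole has a simply
connected neighborhood in the previous domain that reaches the boundary
along a piece of one arc. A conformal map of this neighborhood onto the
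half-disk is a chart. So Theorem \ref{main} applies at each step, and
expresses the new function of the moduli in terms of the derivatives of
the previous one.
\end{proof}

The first terms of the series are
$$P(\Sigma\setminus K)=P(\Sigma)+c(K)\,L_{-2}P(\Sigma)
+\tfrac14\,\delta_1c(K)\,L_{-3}P(\Sigma)+\cdots.$$
At the next level the Gram matrix of $L_{-1}^2T$ and $L_{-2}T$ is
$\left(\begin{smallmatrix}40&12\\12&8\end{smallmatrix}\right)$. If $K$
is the disk of center $ih$ and radius $r$, and $d=\sqrt{h^2-r^2}$, then
$$e^{-m}=\frac r{h+d},\qquad c(K)=d^2\Big(4A_\sigma(m)-\frac13\Big).$$
Poisson summation in (\ref{Am}) gives
$$A_\sigma(m)=\frac1{12}+(-1)^\sigma\,\frac{3\pi}4\,e^{-5m/4}
+O(me^{-2m}),\qquad m\to\infty.$$
Thus a small hole has an effect of order $r^{5/4}$, as the four-arm
exponent requires, with a sign that depends on its color. For such a
hole, centered at $z$ in a conformal rectangle, the terms $a_2,a_3,a_4$
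reproduce to leading order in $r$ the expansion of
$(\Im z)^{3/4}\Delta_4\prod_i|x_i-z|^{-1}$. This is the density of
pivotal points predicted in \cite{FKZ}. These two checks are not used in
the proofs.

Two questions are left open. We have proved ordinary convergence of
$\sum a_n$ only when $K$ is small in its chart; for the other holes we
rely on the summation (\ref{sum}). Also, Theorem \ref{main} removes only
holes that are not named in the event. For an event that names three
boundary components, such as their being all joined together, it reduces
the problem to the triply connected case, but does not evaluate that
case.

\end{document}
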